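# The Neukirch–Uchida theorem for finite sets of primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there is an absolute integer $N$ with the following property. Every isomorphism between étale fundamental groups of rings of $S$-integers in which $N$ is invertible, with $S$ finite, comes from a unique isomorphism of fields. In particular, $\pi_1(\operatorname{Spec}\mathcal O_K[1/N])$ determines the number field $K$.

## 1. Introduction

Let $K\subset\overline{\mathbb Q}$ be a number field and $S$ a set of places of $K$. All such sets are assumed to contain the archimedean places. Let $K_S$ be the maximal extension of $K$ unramified outside $S$, and put $G_{K,S}=\operatorname{Gal}(K_S/K)$. A prime number is *invertible* for $S$ if $S$ contains all places above it.

Call an isomorphism of profinite groups $\sigma:G_{K',S'}\to G_{K,S}$ *geometric* if there is a unique field isomorphism $\tau:K_S\to K'_{S'}$ with
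$$\tau\circ\sigma(g)=g\circ\tau\qquad(g\in G_{K',S'}),$$
and this $\tau$ carries $K$ to $K'$ and $S$ to $S'$.

### Previous results

When $S$ and $S'$ consist of all places, every isomorphism is geometric. This is the Neukirch–Uchida theorem [NSW, Ch. XII].

Ivanov [Iv2] obtained a partial extension to "stable" sets, which have positive density. Shimizu recovered the field [Sh1], and then proved geometricity [Sh2], under hypotheses whose main part is a condition on Dirichlet density. The recent variants of Karshon–Shusterman [KS] and the proof of Uchida's conjecture in [OAI] also concern extensions ramified at infinitely many primes.

For finite $S$ we have $G_{K,S}=\pi_1(\operatorname{Spec}\mathcal O_{K,S})$. The problem is then the arithmetic analogue of Tamagawa's theorem on affine curves over finite fields [Ta]. To my knowledge it has remained open, and so has its first step, the recovery of decomposition groups. Ivanov [Iv1] recovered these from the group together with its cyclotomic character. He recovered them from the group alone only under a finiteness hypothesis on Tate–Shafarevich groups.

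### New results

**Theorem A.** *There is an integer $N\ge1$, which can be chosen coprime to any given positive integer, with the following property. Let $K,K'$ be any number fields, and let $S,S'$ be finite sets of places containing those dividing $N$. Then every isomorphism $G_{K',S'}\to G_{K,S}$ is geometric.*

The theorem is unconditional, and $N$ does not depend on the fields.

**Corollary.** *Among such pairs, $(K,S)$ is determined up to isomorphism by the set of finite groups that occur as Galois groups over $K$ unramified outside $S$. Moreover $\operatorname{Out}(G_{K,S})=\operatorname{Aut}(K,S)$. In particular, every automorphism of $\pi_1(\operatorname{Spec}\mathbb Z[1/N])$ is inner.*

Indeed, by Hermite's theorem $G_{K,S}$ has finitely many open subgroups of each index, so it is determined by its finite quotients [FJ, §16.10].

The next two theorems require only three invertible primes.

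**Theorem B.** *Let $S,S'$ be finite, and suppose that the set $\Sigma$ of primes invertible for both has at least three elements. Let $\sigma:G_{K',S'}\to G_{K,S}$ be an isomorphism. There is a unique bijection $x\mapsto x'$ from the finite places of $K_S$ above $S$ to those of $K'_{S'}$ above $S'$ such that the decomposition groups satisfy $\sigma(D_{x'})=D_x$. It is equivariant. For $p\in\Sigma$, we have $x\mid p$ if and only if $x'\mid p$.*

**Theorem C.** *In the setting of Theorem B, assume the weak $p$-adic Schanuel conjecture for one $p\in\Sigma$: $\mathbb Q$-linearly independent $p$-adic logarithms of algebraic numbers are algebraically independent. Then $\sigma$ is geometric.*

Only Theorem C is conditional. We do not compute a value of $N$.

### Method

The main idea comes from Betina–Deo–Fité [BDF]. They bound a Selmer group of an Artin representation by the kernel of a matrix of $p$-adic logarithms of units. The Galois structure of the units and the Baker–Brumer theorem show that different blocks of this matrix involve independent logarithms. Schanuel's conjecture then determines its rank.

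In our setting, $\sigma$ forces two such kernels, one from each field, to match. If $\sigma$ is not geometric, the two blocks are independent, and this proves Theorem C. For Theorem A, a prime of $S$ supplies one further linear relation. That relation is exactly enough to replace Schanuel's conjecture by a theorem of Waldschmidt and Roy.

The unconditional argument (§5) requires $\sigma$ to come from field embeddings locally at one prime. We obtain this from CM fields (§6) and automorphic forms (§7).

Multiple $\mathbb Z_p$-extensions are also used in [Sh1]. Additive characters, the faithful Galois action on them, and transcendence appear in [OAI], where infinitely many primes are available.

## 2. Notation and quoted results

From now on we are in the setting of Theorem B. Put $G=G_{K,S}$ and $G'=G_{K',S'}$. Let $X$ and $X'$ be the two profinite sets of places in that theorem.

We write $G_L$ for an absolute Galois group, $I_x$ for an inertia group and $\chi_p$ for the cyclotomic character. For an algebraic extension $\Omega$ of $\mathbb Q$ with a place $x$, let $\Omega_x$ be the union of the completions of its number subfields. For $g\in G_{K'}$, we write $\sigma(g)$ for the image under $\sigma$ of the restriction of $g$.

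**(I1)** [CC, Théorème 5.1]. Let $p\ne r$ be primes, and let $\Omega$ be the maximal extension of $\mathbb Q$ unramified outside $pr\infty$. Then $\Omega_x$ is algebraically closed for $x\mid p$. Consequently, if $p,r\in\Sigma$ and $x\in X$ lies above $p$, then $D_x$ is a full local Galois group and acts faithfully on $\Omega$.

**(I2)** [Mo, Proposition 1.2.1, Theorem 1.1.1]. An isomorphism between absolute Galois groups of $p$-adic fields preserves inertia groups, cyclotomic characters and degrees over $\mathbb Q_p$. Via reciprocity it induces an isomorphism of unit groups. These Galois groups have trivial centre.

**(I3)** [Sc, Theorem 1.1(ii)]. Let $k$ be a number field, $\ell$ an odd prime, and $R,T,T_0$ disjoint finite sets of finite places. There is a finitely ramified Galois pro-$\ell$ extension of $k$ that is completely split at $T$, is unramified at $T_0$, and realizes the maximal pro-$\ell$ extension of $k_v$ for every $v\in R$.

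Whenever a prime $p$ is in use, we fix $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$ and write $\log$ for the $p$-adic logarithm. Put
$$\mathcal U=\overline{\mathbb Z}^{\times}\otimes_{\mathbb Z}\overline{\mathbb Q},\qquad \mathcal U_r=\overline{\mathbb Z}[1/r]^{\times}\otimes_{\mathbb Z}\overline{\mathbb Q},$$
with $G_{\mathbb Q}$ acting on the first factor.

**(I4)** (Dirichlet–Minkowski). If $W$ is an Artin representation of $G_{\mathbb Q}$ over $\overline{\mathbb Q}$ and $c$ is a complex conjugation, then
$$\dim\operatorname{Hom}_{G_{\mathbb Q}}(W,\mathcal U)=\dim W^c-\dim W^{G_{\mathbb Q}}.$$

**(I5)** (Baker–Brumer [Br]). For $r\ne p$, the $\overline{\mathbb Q}$-linear map $\log:\mathcal U_r\to\overline{\mathbb Q}_p$ is injective.

**(I6)** (Waldschmidt–Roy [Ro, Corollary 1]; see also [Ma, §2.2]). Let $V$ be a $\overline{\mathbb Q}$-space of dimension $n>0$. Let $Z$ be a finite-dimensional $\overline{\mathbb Q}$-space of linear maps from $V$ to the $\overline{\mathbb Q}$-span of the logarithms of algebraic numbers. Put
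$$\vartheta=\min_{0\ne M\subset V}\frac{\dim Z|_M}{\dim M}.$$
Then the $\overline{\mathbb Q}_p$-span of $Z$ in the dual of $V\otimes\overline{\mathbb Q}_p$ has dimension at least $n\vartheta/(1+\vartheta)$.

The automorphic results that we need are stated in §7.

## 3. Recovering decomposition groups

For a profinite set $Y$, let $\mathbb Z_p[[Y]]$ be the module of $\mathbb Z_p$-valued measures on $Y$. Let $J(Y)$ be the submodule of measures of total mass zero.

**Lemma 3.1.** *Let a profinite group act continuously on $Y$.*

1. *If $g\mu=b\mu$ with $b\in\mathbb Z_p^\times$ of infinite order, then $\mu=0$.*
2. *A pro-$p$ group that fixes a measure of mass $1$ fixes a point.*
3. *A group isomorphic to $\mathbb Z_p$ that fixes $y$ and acts freely on $Y\setminus\{y\}$ fixes no nonzero element of $J(Y)$.*

*Proof.* (1) Each compact open set $C$ is stable under some power $g^k$ with $k\geq1$. Hence $\mu(C)=b^k\mu(C)$.

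(2) Every finite equivariant quotient of $Y$ has a fixed point, since otherwise the mass would be divisible by $p$. Now pass to the limit.

(3) Let $\mu$ be invariant. Let $C\subset Y\setminus\{y\}$ be compact open, with stabilizer $\Gamma$. A generator of $\Gamma^{p^k}$ has no fixed point on $C$, so it has none on some finite $\Gamma$-quotient of $C$. All orbits in that quotient have length divisible by $p^k$, and therefore $p^k\mid\mu(C)$. As $k$ is arbitrary, $\mu(C)=0$. So $\mu$ is a multiple of the Dirac measure $\delta_y$. ∎

The next lemma uses the Kummer argument of [Iv1, §2.3].

**Lemma 3.2.** *Let $\Omega$ be a Galois extension of a number field $k$ with $\mu_{p^\infty}\subset\Omega$, and let $x\nmid p$ be a finite place of $\Omega$. Suppose that, for every finite Galois subextension $L/k$, the field $\Omega$ contains all $p$-power roots of a generator $a$ of some positive power of the prime $x|_L$.*

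*Then a Sylow $p$-subgroup $P$ of $I_x$ is isomorphic to $\mathbb Z_p$. A nontrivial element of $P$ fixes no finite place $z\ne x$ with $z\nmid p$.*

*Proof.* The group $P$ is a quotient of $\mathbb Z_p$. The extension $L(\mu_{p^\infty},a^{1/p^\infty})/L$ has inertia group $\mathbb Z_p$ at $x$, and is unramified at the other primes of $L$ not dividing $p$. So $P\cong\mathbb Z_p$, and $P\cap\operatorname{Gal}(\Omega/L)$ acts faithfully on this extension.

Suppose that $1\ne u\in P$ fixes $z$. We have $\chi_p(u)=1$, and $\chi_p$ is injective on the Sylow $p$-subgroup of $D_z/I_z$. Hence $u\in I_z$. Choose $L$ with $x|_L\ne z|_L$. A nontrivial power of $u$ then fixes $L$ and acts trivially on the extension above, a contradiction. ∎

**Lemma 3.3.** *For odd $p\in\Sigma$ there is an isomorphism of compact $G$-modules*
$$\varprojlim_{U,k}H^2(U,\mathbb Z/p^k)\cong J(X)\otimes\chi_p^{-1}.$$
*Here $U$ runs over the open normal subgroups of $G$, and the transition maps in $U$ are corestrictions.*

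*Proof.* This is the usual description of the dualizing module. Suppose that the fixed field of $U$ contains $\mu_{p^k}$. Poitou–Tate duality [NSW, 8.6.10] gives a natural exact sequence
$$0\to\mu_{p^k}\to\prod_{U\backslash X}\mu_{p^k}\to H^2(U,\mathbb Z/p^k)^\vee\to H^1(U,\mu_{p^k}).$$
The last term vanishes in the direct limit over $U$. The limit of the third term is therefore $C(X,\mu_{p^k})/\mu_{p^k}$. Dualize and let $k$ vary. ∎

### Proof of Theorem B

Identify $G'$ with $G$ through $\sigma$, and fix $x\in X$. Choose distinct $p,r\in\Sigma$, with $p$ odd and neither lying below $x$.

By Lemma 3.2 and the structure of tame ramification, a Sylow $p$-subgroup of $D_x$ has the form
$$T=\langle u\rangle\rtimes\langle\varphi\rangle\cong\mathbb Z_p\rtimes\mathbb Z_p,\qquad \varphi u\varphi^{-1}=u^\alpha,\qquad 1\ne\alpha\in1+p\mathbb Z_p,$$
with $u\in I_x$. Angle brackets denote closed subgroups.

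The group $\langle u\rangle$ acts freely on $X\setminus\{x\}$. At places not above $p$, this is Lemma 3.2. At places above $p$, it follows from (I1), because $I_x$ acts trivially on every extension of $\mathbb Q$ unramified outside $pr\infty$.

Put $J=J(X)$ and $J'=J(X')$. The left side of Lemma 3.3 depends only on the group. So $J'\cong J\otimes\theta$ for some character $\theta:G\to\mathbb Z_p^\times$. Now $\theta(T)$ is torsion-free and $u^{\alpha-1}$ is a commutator, so $\theta(u)=1$.

By Lemma 3.1(3), $u$ fixes no nonzero element of $J'$. The splitting $\mathbb Z_p[[X]]=J\oplus\mathbb Z_p\delta_x$ also gives
$$J'/(u-1)J'\cong J(\langle u\rangle\backslash X)\otimes\theta. \tag{3.1}$$

*Claim: $\varphi-\alpha$ is injective on the module (3.1).*

If $\theta(\varphi)\ne\alpha$, this follows from Lemma 3.1(1).

Suppose instead that $\theta(\varphi)=\alpha$. Then $\theta$ is injective on $T/\langle u\rangle$. If $g\in T$ fixes some $z\ne x$ in $X$, then $\delta_z-\delta_x$ gives a nonzero element of $J'$ on which $g$ acts by $\theta(g)$. Lemma 3.1(1) forces $\theta(g)=1$. Hence $g\in\langle u\rangle$, and so $g=1$. Thus $T/\langle u\rangle$ acts freely on $\langle u\rangle\backslash(X\setminus\{x\})$, and Lemma 3.1(3) proves the claim.

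Take $\mu\in\mathbb Z_p[[X']]$ of mass $1$, and put $\nu=(u-1)\mu\in J'$. Then
$$\varphi\nu=(u^\alpha-1)\mu+(u^\alpha-1)(\varphi\mu-\mu)\equiv\alpha\nu\pmod{(u-1)J'}.$$
By the claim, $\nu\in(u-1)J'$. After changing $\mu$ by an element of $J'$, we obtain a $u$-invariant measure of mass $1$ on $X'$. It is unique, because $u$ has no invariants in $J'$. By Lemma 3.1(2) it is a Dirac measure $\delta_{x'}$. Since $T$ normalizes $\langle u\rangle$, it fixes $x'$.

The space $D_x/T$ is an inverse limit of transitive finite $D_x$-sets of order prime to $p$. It therefore carries an invariant $\mathbb Z_p$-valued measure of mass $1$. The image of this measure under $gT\mapsto gx'$ is $D_x$-invariant, so by uniqueness it equals $\delta_{x'}$. Thus $x'$ is the unique point of $X'$ fixed by $D_x$.

By symmetry, $D_x\subset D_{x'}\subset D_z$ for some $z\in X$. Since $u$ fixes only $x$, we have $z=x$. This gives the bijection, together with its uniqueness and equivariance.

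Finally, let $p\in\Sigma$ be arbitrary. If $x\nmid p$, a Sylow $p$-subgroup of $D_x$ is metabelian. If $x\mid p$, then by (I1) it contains the wild inertia group, which is free pro-$p$ of infinite rank. So the condition $x\mid p$ is preserved. ∎

By (I1) and (I2), the isomorphisms $D_{x'}\to D_x$ at places above $\Sigma$ preserve inertia groups and cyclotomic characters.

## 4. Additive characters

Fix $p\in\Sigma$. For a number field $L$, put
$$H_L=\operatorname{Hom}_{\rm cont}(G_L,\mathbb Q_p),\qquad Y_L=\operatorname{Hom}(L,\overline{\mathbb Q})=\operatorname{Hom}(L,\overline{\mathbb Q}_p).$$
These characters are unramified outside $p$. Restriction is injective on them, so we may form $H=\bigcup_LH_L$. The group $G_{\mathbb Q}$ acts on $H$ by $(\gamma\lambda)(h)=\lambda(\gamma^{-1}h\gamma)$. Inflation–restriction gives $H^{G_L}=H_L$.

For a function $w:Y_L\to\overline{\mathbb Q}_p$, write
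$$\langle w,a\rangle=\sum_{y\in Y_L}w(y)\log y(a).$$
The *weight* $w_\kappa$ of $\kappa\in H_L\otimes\overline{\mathbb Q}_p$ is defined by
$$\kappa(\operatorname{rec}z)=\langle w_\kappa,z\rangle\qquad\big(z\in(\mathcal O_L\otimes\mathbb Z_p)^\times\big).$$
We normalize reciprocity so that $\log\chi_p$ has constant weight $1$.

By class field theory, $\kappa\mapsto w_\kappa$ is injective, and its image consists of the $w$ that annihilate $\mathcal O_L^\times$. In particular $\dim H_L=r_2(L)+1+\delta_L$, where $\delta_L$ is the dimension of the kernel of $\log:\mathcal O_L^\times\otimes\mathbb Q_p\to L\otimes\mathbb Q_p$.

**Lemma 4.1.** *Let $F$ be totally complex of degree $n$. A subspace of $H_F$ of codimension less than $n/4$ has pointwise stabilizer $G_F$ in $G_{\mathbb Q}$.*

*Proof.* Otherwise the subspace lies in $H_{F_0}$ for a proper subfield $F_0$ of $F$. But $\delta_{F_0}\le\delta_F$ and $r_2(F)-r_2(F_0)\ge n/4$. ∎

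For a number field $L\subset K_S$, not necessarily containing $K$, let $L'\subset K'_{S'}$ be the fixed field of
$$\{g\in G':\sigma(g)\text{ fixes }L\text{ pointwise}\}.$$
Every $\mathbb Z_p$-extension of $L$ lies in $K_S$. So composition with $\sigma$ defines compatible linear maps $\sigma^*:H_L\to H_{L'}$. If $g\in G_{K'}$, and $\tilde g\in G_K$ lifts $\sigma(g)$, then
$$g\,\sigma^*\lambda=\sigma^*(\tilde g\lambda). \tag{4.1}$$
We also have $\sigma^*\log\chi_p=\log\chi_p$, since the two sides agree on the inertia groups above $p$.

**Lemma 4.2.** *Let $x\in X$ lie above $r\in\Sigma\setminus\{p\}$. Let $a\in L$ and $a'\in L'$ generate positive powers of $x|_L$ and $x'|_{L'}$ having the same absolute norm $r^k$. Then*
$$\langle w_\kappa,a\rangle=\langle w_{\sigma^*\kappa},a'\rangle\qquad\text{for all }\kappa\in H_L\otimes\overline{\mathbb Q}_p.$$

*Proof.* On the decomposition group at $x$ we have $\kappa=b\log\chi_p$ for some scalar $b$. Global reciprocity, applied to $\kappa-b\log\chi_p$ and $a$, gives $\langle w_\kappa,a\rangle=b\log r^k$. On the decomposition group at $x'$ we have $\sigma^*\kappa=b\log\chi_p$ with the same $b$. So the right side also equals $b\log r^k$. ∎

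Let $\Omega\subset K_S$ be a $G$-stable subfield. We say that $\tau\in G_{\mathbb Q}$ *induces $\sigma$ on $\Omega$* if $\tau\sigma(g)a=g\tau a$ for all $g\in G_{K'}$ and $a\in\Omega$.

**Lemma 4.3.** *Let $H^\circ\subset H$ be a $G_{\mathbb Q}$-stable subspace. Suppose that the following hold for a cofinal family of number fields $F\subset\Omega$:*

- *the pointwise stabilizer of $H^\circ\cap H_F$ is $G_F$;*
- *$\sigma^*$ agrees on $H^\circ\cap H_F$ with some element of $G_{\mathbb Q}$.*

*Then some $\tau$ induces $\sigma$ on $\Omega$.*

*Proof.* By compactness of $G_{\mathbb Q}$, a single $\tau$ agrees with $\sigma^*$ on $H^\circ\cap H_F$ for all $F\subset\Omega$. By (4.1), the element $\tilde g^{-1}\tau^{-1}g\tau$ fixes all these spaces pointwise. It therefore fixes $\Omega$ pointwise. ∎

**Lemma 4.4.** *Suppose that $\tau$ induces $\sigma$ on $K_S$, and that some element induces $\sigma^{-1}$ on $K'_{S'}$. Then $\sigma$ is geometric.*

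*Proof.* The defining identity gives $\tau K\subset K'$. By symmetry $[K':\mathbb Q]\le[K:\mathbb Q]$, so $\tau K=K'$. An element $g\in G_{K'}$ fixes $\tau K_S$ pointwise exactly when $\sigma(g)=1$. Hence $\tau K_S=K'_{S'}$. By Lemma 3.2, the finite places of $S$ are precisely those ramified in $K_S$, so $\tau S=S'$.

Two choices of $\tau$ differ by an automorphism of $K_S$ that commutes with $G$. Such an automorphism fixes $H_F$ pointwise for every number field $F$ with $K\subset F\subset K_S$. It is trivial by Lemma 4.1. ∎

## 5. From local to global by transcendence

We say that $\sigma$ is *locally geometric on $\Omega$ at $p$* if, for every $x\in X$ above $p$, there is a $\mathbb Q_p$-embedding
$$j_x:\Omega_x\to(K'_{S'})_{x'}\qquad\text{with}\qquad j_x\sigma(g)=gj_x\quad(g\in D_{x'}).$$

**Proposition 5.1.** *Let $p\in\Sigma$. Let $\Omega\subset K_S$ be a $G$-stable field that contains every $\mathbb Z_p$-extension of each of its number subfields. Assume:*

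1. *$\sigma$ is locally geometric on $\Omega$ at $p$.*
2. *There are an imaginary quadratic field $E\subset\Omega$ and an element $\eta\in H_E$ such that no complex conjugation fixes $\sigma^*\eta$.*

*Then some $\tau\in G_{\mathbb Q}$ induces $\sigma$ on $\Omega$.*

*Proof.* **Step 1: the effect of $\sigma^*$ on weights.** Choose $j_x$ at one point of each $G$-orbit, and extend by the rule $j_{\sigma(g)x}=gj_x\sigma(g)^{-1}$. This is well defined by hypothesis (1).

For an embedding $y':K'_{S'}\to\overline{\mathbb Q}_p$ inducing the place $x'$, put $\beta(y')=y'\circ j_x|_\Omega$. Then
$$\beta(y'g)=\beta(y')\sigma(g)\qquad(g\in G'). \tag{5.1}$$
For each number field $L\subset\Omega$, we thus obtain a map $\beta:Y_{L'}\to Y_L$. It is surjective, because every $\mathbb Q_p$-embedding of $j_x(L_x)$ into $\overline{\mathbb Q}_p$ extends to $(K'_{S'})_{x'}$.

Any $\kappa\in H_L$ factors through an extension of $L$ inside $\Omega$. Hence the local component of $\sigma^*\kappa$ at $x'$ is the restriction of that of $\kappa$ along $j_x:L_x\to L'_{x'}$. Under local reciprocity, restriction corresponds to the norm. Therefore
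$$w_{\sigma^*\kappa}=w_\kappa\circ\beta. \tag{5.2}$$

**Step 2: reduction to one character.** Let $F$ be a number field of degree $n$ with $E\subset F\subset\Omega$. By Lemmas 4.1 and 4.3, it suffices to show that $\sigma^*$ agrees on $H_F$ with an element of $G_{\mathbb Q}$.

Choose an open normal subgroup $U$ of $G_{\mathbb Q}$ contained in $G_F\cap G_{F'}$. Fix $x_0\in X$ above a prime $r\in\Sigma\setminus\{p\}$. Let $\Lambda\subset H_F$ consist of the characters that vanish on the decomposition group at $x_0$. Then
$$H_F=\Lambda\oplus\mathbb Q_p\log\chi_p.$$

Call $\lambda\in\Lambda$ *generic* if its stabilizer is $G_F$ and no complex conjugation fixes $\sigma^*\lambda$. Both $G_{\mathbb Q}$ and $\sigma^*$ fix $\log\chi_p$. So Lemma 4.1 and hypothesis (2) show that the nongeneric elements lie in finitely many proper subspaces of $\Lambda$.

We shall prove that $\sigma^*\lambda$ is $G_{\mathbb Q}$-conjugate to $\lambda$ for every generic $\lambda$. Granting this, $\Lambda$ is covered by those proper subspaces together with the subspaces
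$$\{\lambda\in\Lambda:\sigma^*\lambda=\tau\lambda\},\qquad \tau\in G_{\mathbb Q}/U.$$
One of the latter must then equal $\Lambda$, and so $\sigma^*=\tau$ on $H_F$.

Suppose, for a contradiction, that $\lambda$ is generic and is not conjugate to $\lambda'=\sigma^*\lambda$. Scale $\lambda$ so that it takes values in $\mathbb Z_p$.

**Step 3: two Artin representations.** Let $\zeta$ be a root of unity of order $p^k$. Take $k$ so large that the distinct conjugates of $\lambda$ and $\lambda'$ remain distinct modulo $p^k$ on $U$.

Put $\psi=\zeta^\lambda$ and $\psi'=\zeta^{\lambda'}$. Let $L/F$ be the cyclic extension cut out by $\psi$. Then $L\subset\Omega$, the character $\psi'$ cuts out $L'/F'$, and $x_0|_F$ splits completely in $L$. Define
$$V=\{w:Y_L\to\overline{\mathbb Q}\ :\ w(yh)=\psi(h)w(y)\text{ for all }h\in\operatorname{Gal}(L/F)\},$$
with the action $(\gamma w)(y)=w(\gamma^{-1}y)$. Define $V'$ in the same way from $L'/F'$ and $\psi'$. These are the representations of $G_{\mathbb Q}$ induced from $\psi^{-1}$ and $\psi'^{-1}$.

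Restricting to $U$ shows that $V$ is irreducible of dimension $n$ and does not occur in $V'$. Moreover, a complex conjugation fixes none of the characters of $U$ that occur in $V$ or $V'$. It therefore has trace zero on every subrepresentation $W$ of $V$ or $V'$, and no such $W$ has nonzero invariants. By (I4),
$$\dim\operatorname{Hom}_{G_{\mathbb Q}}(W,\mathcal U)=\tfrac12\dim W. \tag{5.3}$$

By (5.1) and the surjectivity of $\beta$, the formula $Bw=w\circ\beta$ defines an injective $\overline{\mathbb Q}$-linear map $B:V\to V'$.

**Step 4: the regulator matrix.** For $a\in\mathcal O_L[1/r]^\times$, define an equivariant map
$$\Phi_a:V\to\mathcal U_r,\qquad \Phi_a(w)=\sum_{y\in Y_L}y(a)\otimes w(y).$$
Then $\log\Phi_a(w)=\langle w,a\rangle$. The representation $V$ is a summand of the permutation representation on $Y_L$. So, by Frobenius reciprocity, the maps $\Phi_\varepsilon$ with $\varepsilon\in\mathcal O_L^\times$ span $\operatorname{Hom}_{G_{\mathbb Q}}(V,\mathcal U)$. The same statements hold for $V'$.

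Choose $a$ and $a'$ as in Lemma 4.2 for the place $x_0$. We claim that
$$\Phi_a\notin\operatorname{Hom}_{G_{\mathbb Q}}(V,\mathcal U). \tag{5.4}$$
Fix a valuation of $\overline{\mathbb Q}$ above $r$. Since $x_0|_F$ splits completely in $L$, each fibre of $Y_L\to Y_F$ contains at most one $y$ for which $y(a)$ has nonzero valuation. Some fibre contains one. A nonzero $w\in V$ supported on that fibre proves the claim.

Inside $\operatorname{Hom}_{\overline{\mathbb Q}}(V,\mathcal U_r)$, set
$$Z=\operatorname{Hom}_{G_{\mathbb Q}}(V,\mathcal U)+\operatorname{Hom}_{G_{\mathbb Q}}(V',\mathcal U)\circ B+\overline{\mathbb Q}\,(\Phi_a-\Phi_{a'}\circ B).$$
Let $A\subset V\otimes\overline{\mathbb Q}_p$ be the annihilator of $\mathcal O_L^\times$. By (5.3), $\dim A\ge n/2$.

Every $w\in A$ is the weight of a character $\kappa$, and $Bw$ is the weight of $\sigma^*\kappa$ by (5.2). Hence $Bw$ annihilates $\mathcal O_{L'}^\times$, and Lemma 4.2 gives $\langle w,a\rangle=\langle Bw,a'\rangle$. Thus every element of $\log\circ Z$ vanishes on $A$.

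The $\overline{\mathbb Q}_p$-span of $\log\circ Z$ therefore has dimension at most $n/2$. By (I6) and (I5), there is a nonzero subspace $M\subset V$ with
$$\dim Z|_M\le\dim M. \tag{5.5}$$

**Step 5: independence of the blocks.** Compose the elements of $Z|_M$ with the projection of $\mathcal U_r$ onto its $V$-isotypic part. Since $V$ does not occur in $V'$, the image is
$$\big(\operatorname{Hom}_{G_{\mathbb Q}}(V,\mathcal U)+\overline{\mathbb Q}\,\Phi_a\big)\big|_M.$$
An equivariant map on the irreducible representation $V$ is determined by its restriction to $M$. So (5.3) and (5.4) show that this image has dimension $n/2+1$.

The kernel contains $(\operatorname{Hom}_{G_{\mathbb Q}}(V',\mathcal U)\circ B)|_M$. This space is isomorphic to $\operatorname{Hom}_{G_{\mathbb Q}}(W,\mathcal U)$, where $W\subset V'$ is the subrepresentation generated by $BM$. By (5.3), its dimension is at least $\frac12\dim M$. Hence
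$$\dim Z|_M\ \ge\ \frac n2+1+\frac{\dim M}2\ >\ \dim M.$$
This contradicts (5.5). ∎

## 6. CM fields with two split primes

The following argument compares the valuations of values of algebraic Hecke characters, written additively.

**Proposition 6.1.** *Let $F\subset K_S$ be a CM field, Galois over $\mathbb Q$, in which two distinct primes $s,t\in\Sigma$ split completely. Then $F\subset K'_{S'}$, and there is $e\in\operatorname{Gal}(F/\mathbb Q)$ with the following properties.*

1. *Any lift of $e$ to $G_{\mathbb Q}$ induces $\sigma$ on $F$.*
2. *We have $e(x|_F)=x'|_F$ whenever $x\in X$ lies above a prime $r\in\Sigma\setminus\{s\}$ that splits in an imaginary quadratic subfield of $F$.*

*Proof.* Use §4 with $p=s$. On places above $\Sigma$, Theorem B gives a map $\pi:x'|_{F'}\mapsto x|_F$.

Let $\mathfrak r$ be a place of $\overline{\mathbb Q}$ above $s$ or $t$. The map $y\mapsto y^{-1}\mathfrak r$ identifies $Y_F$ with the places of $F$ above that prime. Define $\beta_{\mathfrak r}:Y_{F'}\to Y_F$ by
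$$\beta_{\mathfrak r}(y')^{-1}\mathfrak r=\pi(y'^{-1}\mathfrak r).$$
Then $\beta_{\gamma\mathfrak r}(\gamma y')=\gamma\beta_{\mathfrak r}(y')$ for all $\gamma\in G_{\mathbb Q}$. Write $\beta$ for the map attached to our fixed place above $s$.

Let $c$ be complex conjugation, and let $w:Y_F\to\mathbb Z$ satisfy $w(cy)=-w(y)$. Since $F$ is CM, $w$ annihilates the units. So $w$ is the weight of a character $\kappa$. On inertia at the $s$-adic place given by $y$, we have $\kappa=w(y)\log\chi_s$. By (I2), the character $\sigma^*\kappa$ has weight $w\circ\beta$.

Let $v'$ be a place of $F'$ above some $r\in\Sigma\setminus\{s\}$, and put $v=\pi(v')$. With $a,a'$ as in Lemma 4.2, the algebraic $s$-adic units
$$\prod_y y(a)^{w(y)}\qquad\text{and}\qquad\prod_{y'}y'(a')^{w(\beta y')}$$
have the same logarithm. They therefore differ by a root of unity.

Take valuations at any place $\mathfrak r\mid r$ of $\overline{\mathbb Q}$, normalized so that $r$ has valuation $1$. The valuation of $y(a)$ is $k/[F_v:\mathbb Q_r]$ if $y^{-1}\mathfrak r=v$, and is $0$ otherwise. The same holds for $a'$. We obtain an equality of averages:
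$$\frac1{[F_v:\mathbb Q_r]}\sum_{y^{-1}\mathfrak r=v}w(y)=\frac1{[F'_{v'}:\mathbb Q_r]}\sum_{y'^{-1}\mathfrak r=v'}w(\beta y'). \tag{6.1}$$

First let $r=t$. The left side then involves a single embedding $y_0$. Take $w=1_{y_0}-1_{cy_0}$. The right side is an average of numbers at most $1$, and it equals $1$. So $\beta y'=y_0$ for every $y'$ in the sum. This says that $\beta=\beta_{\mathfrak r}$ for every $\mathfrak r\mid t$.

It follows that $\beta$ is $G_{\mathbb Q}$-equivariant. Hence $\beta(y')=y'\circ e$ for an embedding $e:F\to F'$. As $F$ is Galois over $\mathbb Q$, we have $e(F)=F$.

Above $t$ we now have $\pi(v')=e^{-1}v'$. By equivariance of $\pi$, the elements $e^{-1}ge$ and $\sigma(g)$ act identically on the places of $F$ above $t$. Since $t$ splits completely, they agree on $F$. This proves (1).

Now let $r$ be as in (2). Put
$$C=\{y:y^{-1}\mathfrak r=v\},\qquad C'=\{y:y^{-1}\mathfrak r=e^{-1}v'\}.$$
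Equation (6.1) says that $w$ has the same average on $C$ and on $C'$. These two sets are equal or disjoint, and the hypothesis on $r$ gives $C\cap cC=\varnothing$. Taking $w=1_C-1_{cC}$ yields $C=C'$, which proves (2). ∎

**Corollary 6.2.** *If $p\in\Sigma\setminus\{s\}$ splits in an imaginary quadratic field $E\subset F$, then $E$ satisfies hypothesis (2) of Proposition 5.1 for $p$.*

*Proof.* Let $\eta\in H_E$ have weight $(1,-1)$. On inertia above $p$ it equals $\pm\log\chi_p$, with the sign determined by the place of $E$. By Proposition 6.1(2) and (I2), the characters $\sigma^*\eta$ and $e\eta$ have the same weight. Thus $\sigma^*\eta=\pm\eta$. Every complex conjugation negates $\eta$. ∎

## 7. A field that is small at $\ell$ and large at $q$

Fix a positive integer $M_0$. Choose six distinct odd primes not dividing $M_0$ as follows.

- Choose $d_1,d_2\equiv3\pmod4$. Put $E=\mathbb Q(\sqrt{-d_1})$ and $E_1=E(\sqrt{-d_2})$.
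- Choose $\ell$ and $q$ completely split in $E_1$.
- Choose $s$ and $t$ completely split in $E_1(\mu_\ell)$.

The field $E_1$ is unramified over its real subfield $E_1^+$ at all finite places.

Let $\mathcal K$ be the maximal pro-$\ell$ extension of $\mathbb Q_\ell(\mu_\ell)$. Let $\Omega_2$ be the compositum of all number fields that are unramified outside $d_1d_2\ell qt\infty$ and whose completions above $\ell$ all embed in $\mathcal K$.

The field $\Omega_2$ is Galois over $\mathbb Q$ and contains $E(\mu_{\ell^\infty})$. Since $\mathcal K$ has no nontrivial Galois $\ell$-extension, $\Omega_2$ contains every Galois pro-$\ell$ extension, unramified outside $\ell q$, of each of its number subfields.

**Proposition 7.1.** *For $x\mid q$, the field $(\Omega_2)_x$ is algebraically closed.*

We follow Chenevier's method [Ch], adding a Steinberg condition at $\ell$. Let $n\ge2$, and let $\mathbf U$ be the unitary group over $E_1^+$ of the form $\sum z_i\bar z_i$ on $E_1^n$. It is compact at infinity and extends to a reductive group over $\mathcal O_{E_1^+}$. At split places it is $\mathrm{GL}_n$. Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. We use three results.

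**(A1)** [Ko, Theorems 2 and 2′]. There is $f_{\rm EP}\in C_c^\infty(\mathrm{PGL}_n(\mathbb Q_\ell))$ with $f_{\rm EP}(1)\ne0$ whose trace vanishes on every irreducible unitary representation other than the trivial and Steinberg representations.

**(A2)** [La, Corollaire 5.3]; see [NT, §1]. An automorphic representation $\pi$ of $\mathbf U$ has a base change $\Pi$ to $\mathrm{GL}_n$ over $E_1$, which is an isobaric sum of conjugate self-dual discrete representations. It agrees with $\pi$ at split places and is unramified wherever $\pi$ is. If $\pi_\infty$ is trivial, then $\Pi$ is regular algebraic of weight zero.

**(A3)** See [Ca] and [NT, Notation]. If this weight zero $\Pi$ is cuspidal, it has a Galois representation $\rho:G_{E_1}\to\mathrm{GL}_n(\overline{\mathbb Q}_\ell)$. Above $\ell$, the representation $\rho$ is de Rham with Hodge–Tate weights $0,\dots,n-1$, where $\chi_\ell$ has weight $-1$. At every finite place $v$, its Frobenius-semisimplified Weil–Deligne representation corresponds to $\Pi_v|\det|^{(1-n)/2}$.

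*Proof of Proposition 7.1.* Let $W$ be an irreducible representation of $G_{\mathbb Q_q}$ with finite image and dimension $n\ge2$. Let $\pi_W$ be the corresponding unitary supercuspidal representation. Define a function $f=\prod f_v$ on the adelic points of $\mathbf U$ as follows.

- At each place above $\ell$, take the pullback of $f_{\rm EP}$ multiplied by $1_{|\det|=1}$.
- At one place $\mathfrak q$ above $q$, take a matrix coefficient of $\pi_W^\vee$ that is nonzero at $1$, multiplied by $1_{|\det|=1}$.
- At one place above $t$, take the characteristic function of the principal congruence subgroup of level $t^k$.
- At the other finite places, take the characteristic function of the integral points. At infinity, take $1$.

This function is compactly supported, and $f(1)\ne0$.

Suppose that $f(g^{-1}\gamma g)\ne0$ with $\gamma\in\mathbf U(E_1^+)$. The coefficients of the characteristic polynomial of $\gamma$ lie in a compact adelic set independent of $k$. So this polynomial belongs to a fixed finite set. It is also congruent to $(T-1)^n$ modulo $t^k$ at a place above $t$. For large $k$, the element $\gamma$ is therefore unipotent. As it lies in a compact real group, $\gamma=1$.

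For such $k$, the trace of $f$ on $L^2$ of the compact automorphic quotient is $f(1)$ times the volume, which is nonzero. Hence some automorphic $\pi$ has $\operatorname{tr}\pi_v(f_v)\ne0$ at every place $v$.

This $\pi$ is trivial at infinity and unramified outside $\ell qt$. By Schur orthogonality, $\pi_{\mathfrak q}$ and $\pi_W$ share a constituent on the subgroup $|\det|=1$. So $\pi_{\mathfrak q}$ is an unramified twist of $\pi_W$.

For $v\mid\ell$, the central character of $\pi_v$ is unramified. After a unitary unramified twist we may regard $\pi_v$ as a representation of $\mathrm{PGL}_n(\mathbb Q_\ell)$. Then $\operatorname{tr}\pi_v(f_v)$ is a nonzero multiple of
$$\sum_\xi\operatorname{tr}(\pi_v\otimes\xi\circ\det)(f_{\rm EP}),$$
where $\xi$ runs over the unramified characters with $\xi^n=1$. By (A1), $\pi_v$ is an unramified twist of the trivial or the Steinberg representation.

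The base change $\Pi$ has a supercuspidal component, so it is cuspidal and hence generic. All its components above $\ell$ are therefore unramified twists of the Steinberg representation. Let $\rho$ be as in (A3).

At a place above $\ell$, the representation $\rho$ is semistable, and its monodromy operator $\mathcal N$ has rank $n-1$. Its Frobenius slopes are $b,b+1,\dots,b+n-1$ for some $b$. Equality of the total Hodge and Newton numbers gives $b=0$.

The submodule $\ker\mathcal N^j$ then has Newton number $j(j-1)/2$. This is the least possible Hodge number of a submodule of dimension $j$. So $\ker\mathcal N^j$ is weakly admissible. It follows that the local representation has a full flag with graded pieces $\nu\chi_\ell^{-i}$ for $0\le i<n$, with a single unramified character $\nu$. Consequently $G_{\mathbb Q_\ell(\mu_\ell)}$ acts on $\operatorname{ad}\rho$ through a pro-$\ell$ group.

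The field cut out by $\operatorname{ad}\rho$ thus lies in $\Omega_2$. At a place above $\mathfrak q$, the representation $\operatorname{ad}\rho$ restricts to $\operatorname{ad}W$. Hence an element of $G_{\mathbb Q_q}$ that fixes $(\Omega_2)_x$ pointwise acts by a scalar on $W$. This holds for every $W$, so the element is central in every finite quotient of $G_{\mathbb Q_q}$. By (I2) it is trivial. ∎

## 8. Proof of Theorem A

**Choice of $N$.** Let $k_0$ be the maximal real subfield of $E(\mu_\ell)$. Since $k_0E=E(\mu_\ell)$ and $\ell$ splits in $E$, the completions of $k_0$ above $\ell$ equal $\mathbb Q_\ell(\mu_\ell)$.

Apply (I3) to $k_0$, taking $R$, $T$ and $T_0$ to be the places above $\ell$, $st$ and $M_0$ respectively. The resulting extension is totally real because $\ell$ is odd. Let $\Omega_1$ be the compositum of $E$ with its Galois closure over $\mathbb Q$. Then:

- $\Omega_1$ is a union of CM fields that are Galois over $\mathbb Q$ and contain $E$;
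- $s$ and $t$ split completely in $\Omega_1$;
- $(\Omega_1)_x\supset\mathcal K$ for every $x\mid\ell$;
- $\Omega_1$ is ramified at finitely many primes, none dividing $M_0$.

Let $N$ be the product of $d_1d_2\ell qst$ and the primes ramified in $\Omega_1$. It is coprime to $M_0$.

Now let $\sigma$ be as in Theorem A. Both $\Omega_1$ and $\Omega_2$ lie in $K_S\cap K'_{S'}$. By Corollary 6.2, hypothesis (2) of Proposition 5.1 holds for $p=\ell$ and for $p=q$.

**Step 1: $\sigma$ is locally geometric on $\Omega_2$ at $\ell$.** By Proposition 6.1 and compactness, some $\tau_1$ induces $\sigma$ on $\Omega_1$ and carries $x|_{\Omega_1}$ to $x'|_{\Omega_1}$ for all $x\mid\ell$. Its extensions to the completions show that $\sigma$ is locally geometric on $\Omega_1$ at $\ell$. Now restrict these embeddings, using
$$(\Omega_2)_x\subset\mathcal K\subset(\Omega_1)_x.$$

**Step 2: some $\tau_2$ induces $\sigma$ on $\Omega_2$.** This is Proposition 5.1 with $p=\ell$.

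**Step 3: $\sigma$ is locally geometric on $K_S$ at $q$.** Let $x\mid q$, and let $g\ne1$ lie in a Sylow $\ell$-subgroup of $I_{x'}$. By Proposition 7.1, $g$ acts nontrivially on $\Omega_2$. Since $\sigma(g)$ fixes $x$, the element $g$ fixes the place $\tau_2(x|_{\Omega_2})$.

Lemma 3.2, applied to $\Omega_2/\mathbb Q$ with $p=\ell$, gives
$$\tau_2(x|_{\Omega_2})=x'|_{\Omega_2}.$$
Thus $\tau_2$ extends to a $\mathbb Q_q$-isomorphism $j_x:(\Omega_2)_x\to(\Omega_2)_{x'}$ satisfying $j_x\sigma(h)=hj_x$ for all $h\in D_{x'}$. By Proposition 7.1, its domain is all of $(K_S)_x$.

**Step 4: conclusion.** Apply Proposition 5.1 with $p=q$ and $\Omega=K_S$. It gives an element that induces $\sigma$ on $K_S$. The same argument applies to $\sigma^{-1}$. By Lemma 4.4, $\sigma$ is geometric. ∎

## 9. Proof of Theorem C

Here $\ell$ denotes any prime of $\Sigma\setminus\{p\}$. We form the spaces $H$ and $H_F$ using $\ell$, but continue to use $p$-adic characters when speaking of weights. Let $H^\circ\subset H$ consist of the characters that vanish on all decomposition groups above $p$.

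Take a number field $F$ with $K\subset F\subset K_S$, large enough that $F$ and $F'$ are totally complex and all their local degrees at $p$ are at least $5$. By Theorem B and (I2), $F$ and $F'$ have the same degree $n$.

The map $\sigma^*$ identifies $\Lambda=H^\circ\cap H_F$ with $H^\circ\cap H_{F'}$. Both subspaces have codimension at most $n/5$, so Lemma 4.1 applies to them. As in Step 2 of Proposition 5.1, and by Lemmas 4.3 and 4.4, it suffices to prove the following statement.

> If $\lambda\in\Lambda$ and $\sigma^*\lambda$ have stabilizers $G_F$ and $G_{F'}$, then they are conjugate.

Suppose that they are not conjugate. Using a root of unity of order $\ell^k$, form $L_k$, $V_k$ and $V'_k$ as in Step 3 of that proof. Let $A_k$ and $A'_k$ be the annihilators of the units in $V_k\otimes\overline{\mathbb Q}_p$ and $V'_k\otimes\overline{\mathbb Q}_p$.

Choose five large, widely spaced values of $k$. Restriction to the subgroup $U$ shows that the ten representations $V_k,V'_k$ are irreducible of dimension $n$ and pairwise nonisomorphic. Here the spacing ensures that different values of $k$ give characters of $U$ of different orders. By (5.3), each of the ten representations occurs in $\mathcal U$ with multiplicity $n/2$.

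Choose $x_v\in X$ above each place $v\mid p$ of $F$. Since $v$ splits completely in $L_k$, every $y\in Y_F$ inducing $v$ has a unique extension to $L_k$ inducing $x_v|_{L_k}$. Evaluation at these extensions identifies $V_k$ with $\overline{\mathbb Q}^n$. Use the places $x_v'$ to identify $V'_k$ with $\overline{\mathbb Q}^n$ in the same way.

Each of the spaces $A_k,A'_k$ is now the kernel of an $(n/2)\times n$ matrix with entries in $\log\mathcal U$. By the isotypic decomposition of $\mathcal U$ and (I5), all the entries of these ten matrices are linearly independent over $\overline{\mathbb Q}$. By the assumed conjecture, they are algebraically independent. The ten kernels, regarded as points of a Grassmannian, therefore generate a field of transcendence degree $10n^2/4$ over $\overline{\mathbb Q}$.

On the other hand, $A_k$ is the space of weights of the $p$-adic additive characters of $G_{L_k}$ on which $\operatorname{Gal}(L_k/F)$ acts by $\psi$. The analogous statement holds for $A'_k$. By (4.1), pullback by $\sigma$ identifies $A_k$ with $A'_k$.

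In our coordinates, this identification is determined by the isomorphisms of local unit groups in (I2) for $F$ and $F'$ at the places $x_v$. These do not depend on $k$. So there is a single matrix $C\in\mathrm{GL}_n(\overline{\mathbb Q}_p)$ with $A'_k=CA_k$ for all five values of $k$. The transcendence degree is then at most
$$5n^2/4+n^2<10n^2/4,$$
a contradiction. ∎
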